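\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
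\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A null gauge and a linear state space\\ for the Yang--Mills heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Yang--Mills heat flow for connections as rough as the Gaussian free field on the 3D torus. The flow is ill-posed on Banach spaces that carry this field, and it has been suggested that a state space for 3D Yang--Mills theory must therefore be non-linear. We show that the obstruction can be removed by a choice of gauge. For $\alpha\in(\frac12,\frac23)$ we construct a Banach space $\cB^\alpha\subset\cC^{-\alpha}$ to which the flow at positive times extends in a locally Lipschitz way. It is defined by a linear gauge condition under which the resonant part of the non-linearity cancels. A solution is gauge equivalent to the flow of an element of $\cB^\alpha$ if and only if its curvature is $o(t^{-(1+\alpha)/2})$ as $t\to0$. Hence $\cB^\alpha$ carries the free field modulo gauge, and we obtain an Uhlenbeck compactness theorem at the regularity expected of the 3D Yang--Mills measure. For semisimple groups, we also show that gauge fixing is unavoidable: every gauge orbit is dense for any norm that carries the free field itself.
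\end{abstract}

\section{Introduction}

We study the Yang--Mills (YM) heat flow in the DeTurck gauge,
\begin{equation}\label{eq:DYM}
\partial_tA_j=\Delta A_j+[A_i,2\partial_iA_j-\partial_jA_i+[A_i,A_j]]\qquad\text{on }(0,T]\times\T^d\;.\tag{DYM}
\end{equation}
Here $d\ge2$, $\T^d=\R^d/2\pi\Z^d$, repeated indices are summed, and $A_t\colon\T^d\to\g^d$ is a connection for a compact connected matrix group $G$ with Lie algebra $\g$. A smooth map $g\colon\T^d\to G$ acts by $g\cdot A=gAg^{-1}-(\dd g)g^{-1}$, and the flow preserves gauge equivalence. The Wilson loops of $A_t$ for $t>0$ are therefore gauge-invariant functions of $A_0$. These \emph{regularised Wilson loops} are the proposed observables of the 3D YM measure \cite{CG13,CC24,CCHS24}.

The equation is locally well-posed in the H\"older--Besov space $\cC^{-\alpha}$ for $\alpha<\frac12$. The Gaussian free field (GFF) on $\T^3$, which models the YM measure on small scales, lies in $\cC^{-\alpha}$ only for $\alpha>\frac12$. Chevyrev \cite{Che24} proved that, for non-Abelian $G$, the flow does not extend continuously to any componentwise normed Banach space that carries the GFF. He took this as evidence that a state space for the 3D YM measure has to be non-linear, as those of \cite{CC24,CCHS24} are.

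Our aim is to show that a linear state space exists once the gauge is chosen well. Informally, the result is the following.

\begin{theorem}\label{thm:informal}
Let $\alpha\in(\frac12,\frac23)$. There is a separable Banach space $\cB^\alpha\subset\cC^{-\alpha}(\T^d,\g^d)$, containing the smooth connections densely, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The solution map of \eqref{eq:DYM} extends to a locally Lipschitz injective map $\cF$ from $\cB^\alpha$ to smooth solutions defined for small $t>0$.
\item A smooth solution of the YM flow on $(0,T]$, in any gauge and with no assumption about an initial value, is gauge equivalent to $\cF(X)$ for some $X\in\cB^\alpha$ if and only if its curvature satisfies $t^{(1+\alpha)/2}|F_t|_\infty\to0$ as $t\to0$.
\end{enumerate}
\end{theorem}

The full statement is Theorem~\ref{thm:main}, and the proof is outlined at the end of Section~\ref{sec:prelim}. The idea is simple. Norm inflation is caused by high frequency waves which interact with themselves and feed the low frequencies. Longitudinal waves, which are pure gauge to first order, have such an interaction too. We prescribe the longitudinal part of a connection as a \emph{linear} function of its transverse part, in such a way that the total interaction cancels. We call this condition a \emph{null gauge}.

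Our first corollary says that $\cB^\alpha$ carries the GFF modulo gauge. Let $\Phi$ be the $\g^3$-valued GFF on $\T^3$, with independent components of variance $|k|^{-2}$ in each Fourier mode $k\neq0$. Let $\Phi^\varepsilon$ be its mollification at scale $\varepsilon$ by an even, smooth, compactly supported kernel.

\begin{corollary}\label{cor:GFF}
Let $d=3$ and $\alpha\in(\frac12,\frac23)$. There is a $\cB^\alpha$-valued random variable $X$ such that, almost surely,
\[
\lim_{\varepsilon\to0}\ \inf_{g\in C^\infty(\T^3,G)}\|g\cdot\Phi^\varepsilon-X\|_{\cB^\alpha}=0\;,
\]
and $\cF(X)$ is gauge equivalent to the flow of $\Phi$ constructed in \cite{CC23,CCHS24}. Moreover, every connection in the state space of \cite{CCHS24} with regularity parameter $\eta>-\alpha$ is gauge equivalent, in the sense of the flow, to an element of $\cB^\alpha$.
\end{corollary}

The last statement applies in particular to the values of the YM Langevin dynamic of \cite{CCHS24} before explosion.

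Uhlenbeck's theorem \cite{Uhl82} turns gauge-invariant bounds into compactness of gauge-fixed connections. Versions at the regularity of the YM measure are known in two dimensions \cite{Che19,CKM26}. Chevyrev--Klose--Mohamed \cite[Sec.~1]{CKM26} ask how such a theorem should be formulated in three. We propose the following answer.

\begin{corollary}\label{cor:Uhl}
Let $\frac12<\alpha'<\alpha<\frac23$. Let $A^n$ be smooth connections whose YM flows exist on $[0,T]$, with curvatures satisfying
\begin{equation}\label{eq:curv_seq}
\sup_n\sup_{t\le T}t^{(1+\alpha')/2}|F^n_t|_\infty<\infty\;.
\end{equation}
Then there are smooth $g_n$ such that $(g_n\cdot A^n)$ is bounded in $\cB^{\alpha'}$ and relatively compact in $\cB^\alpha$. Conversely, a sequence of smooth connections which is bounded in $\cB^{\alpha'}$ satisfies \eqref{eq:curv_seq} for some $T>0$.
\end{corollary}

For the 3D free field, the curvature at time $t$ has size $t^{-3/4}$. A single moment bound with this scaling is enough to produce a gauge-fixed limit.

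\begin{corollary}\label{cor:tight}
Let $d=3$, $p>18$ and $\frac12+\frac3p<\alpha<\frac23$. Let $A^n$ be random smooth connections such that $\sup_n\sup_{t\le1}t^{3p/4}\,\E|F^n_t|_{L^p}^p<\infty$. Then there are random smooth $g_n$ such that the laws of $g_n\cdot A^n$ are tight on $\cB^\alpha$.
\end{corollary}

Regularised Wilson loops are continuous on $\cB^\alpha$ (Remark~\ref{rem:Wilson}), so they pass to the limit in these corollaries. The same statements with $\cC^{-\alpha}$ in place of $\cB^\alpha$ would carry no information, because of our second theorem. It is a gauge-invariant strengthening of the non-existence result of \cite{Che24}, and it does not refer to any flow.

\begin{theorem}\label{thm:dense}
Let $d=3$ and let $\g$ be semisimple. Let $\|\cdot\|$ be a continuous seminorm on $C^\infty(\T^3,\g^3)$ such that $\sup_N\E\|\Pi_N\Phi\|<\infty$, where $\Pi_N$ is the Fourier truncation to $|k|\le N$. Then $\inf_{g}\|g\cdot A-B\|=0$ for all smooth connections $A,B$. In particular, a gauge-invariant function which is $\|\cdot\|$-continuous at one point is constant.
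\end{theorem}

\begin{remark}\label{rem:limits}
We point out what is not proved here. We do not construct the YM measure, nor verify the hypothesis of Corollary~\ref{cor:tight} for an approximation of it, nor start the Langevin dynamic from a general element of $\cB^\alpha$. Our gauge condition is not translation invariant. Finally, the cancellation takes place between waves that decay at different times, and we do not claim that $\cF_t(X)\to X$ as $t\to0$ in the DeTurck gauge. Continuity up to $t=0$ in $\cB^\alpha$ does hold modulo gauge, see Theorem~\ref{thm:main}\ref{pt:zero}.
\end{remark}

We end with the relation to earlier work. Charalambous--Gross \cite{CG13} proposed to use the YM flow to define spaces of rough connections. Cao--Chatterjee \cite{CC24} take the trajectories of the flow modulo gauge as their states. Theorem~\ref{thm:informal}(b) shows that every such trajectory with the stated curvature growth comes from an actual distribution. The flow of the GFF was constructed in \cite{CC23,CCHS24}, and rougher random fields are treated in \cite{CM24,CM26}. In these works the resonant terms are controlled by probabilistic estimates, and the resulting set of initial conditions is non-linear. Linear state spaces were known in two dimensions \cite{Che19,CCHS22}, where the measure is regular enough for the resonance to be harmless.

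Several of our tools are borrowed. The splitting into a linear part, a quadratic part and a remainder follows \cite{CC23,CCHS24}. Realising a prescribed quadratic expression by modulated waves goes back to Nash \cite{Nash54}; here the amplitudes must depend linearly on the data. Choosing a gauge to expose a null structure is familiar from the hyperbolic YM equations \cite{KM95}. Normalising the gauge at a positive flow time is the idea behind the caloric gauge \cite{Oh14}, and it is used for rough data in \cite{BCHZ26}. The Gaussian fields in the proof of Theorem~\ref{thm:dense} are coupled as in \cite{Che24}, following Lyons \cite{Lyo91}.

\section{Preliminaries and main result}\label{sec:prelim}

\subsection{Besov spaces and weighted spaces}

We write $x\lesssim y$ if $x\le Cy$ for a constant $C$, and $|\cdot|_\infty$ for the supremum norm on $\T^d$. Let $e_k(x)=e^{\ii k\cdot x}$ and let $\sigma(D)$ be the Fourier multiplier with symbol $\sigma$. Fix a smooth radial $\varphi\colon\R^d\to[0,1]$, supported in $\{\frac23\le|k|\le\frac32\}$ and equal to $1$ on $\{\frac34\le|k|\le\frac43\}$, such that $\sum_{n\in\Z}\varphi(2^{-n}k)^2=1$ for $k\ne0$. Put $\varphi_n=\varphi(2^{-n}D)$. The space $\cC^s$ is the completion of $C^\infty(\T^d)$ under
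\[
|f|_{\cC^s}=|\hat f(0)|+\sup_{n\ge0}2^{ns}|\varphi_nf|_\infty\;,
\]
which is equivalent to the $B^s_{\infty,\infty}$ norm. See \cite[Ch.~2]{BCD11} for the standard facts that we use.

For $a>0$ and $T\in(0,1]$, let $\cW^a_T$ be the space of continuous $u$ on $(0,T]\times\T^d$ such that $t^{a/2}|u_t|_\infty\to0$ as $t\to0$, with norm $\sup_tt^{a/2}|u_t|_\infty$. Let $\cY^a_T$ be the space of $u\in\cW^a_T$ with $\nabla u\in\cW^{a+1}_T$. Write $\cP f=(\cP_tf)_t$, where $\cP_t=e^{t\Delta}$. The map $\cP\colon\cC^{-a}\to\cY^a_T$ is bounded uniformly in $T$. Conversely, a solution $u\in\cW^a_T$ of the heat equation equals $\cP f$ for a unique $f\in\cC^{-a}$, and $|f|_{\cC^{-a}}\le C_T|u|_{\cW^a_T}$. For $\delta>0$, the Duhamel integral $\cD f_t=\int_0^t\cP_{t-s}f_s\,\dd s$ satisfies
\begin{equation}\label{eq:Duhamel}
|\cD f_t|_\infty+t^{1/2}|\nabla\cD f_t|_\infty\lesssim t^\delta\sup_{s\le t}s^{1-\delta}|f_s|_\infty\;.
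\end{equation}

\subsection{Flow lines}

Fix an invariant inner product on $\g$. Write $F_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j]$ and $\bD_i=\partial_i+[A_i,\cdot\,]$.

\begin{definition}
A \emph{flow line} on a time interval $I$ is a smooth pair $(V,A)\colon I\times\T^d\to\g\times\g^d$ such that
\[
\partial_tA_j=\bD_iF_{ij}+\bD_jV\;.
\]
A smooth $g\colon I\times\T^d\to G$ maps it to the flow line $(gVg^{-1}-(\partial_tg)g^{-1},\,g\cdot A)$. Two flow lines are \emph{gauge equivalent} if they are related in this way on some interval $(0,T')$.
\end{definition}

Solutions of \eqref{eq:DYM} are the flow lines with $V=\dv A$. The choice $V=0$ is the temporal gauge. We use four classical facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:unique} Flow lines which are related by a gauge transformation at one time are so related at all later times \cite[Sec.~6.3]{DK90}. For $d=3$, every smooth connection is the initial value of a flow line on $[0,\infty)$ \cite{Rad92}.
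\item\label{F:smooth} If $A,A'$ solve \eqref{eq:DYM} on $(0,T]$ and $t^{1/2}(|A_t|_\infty+|A'_t|_\infty)\le K$, then
\[
t^{k/2}|\nabla^k(A_t-A'_t)|_\infty\le C_{K,k}\sup_{s\in[t/2,t]}|A_s-A'_s|_\infty\;.
\]
This is interior parabolic regularity, after rescaling to $t=1$.
\item\label{F:Bochner} Along a flow line, the Bochner formulas give
\[
(\partial_t-\Delta)|F|^2\le-2|\bD F|^2+C|F|^3\;,\qquad(\partial_t-\Delta)|\bD F|^2\le C|F|\,|\bD F|^2\;.
\]
\item\label{F:Uhl} For each $K$ there is $C_K$ such that every smooth $A$ with $|F|_\infty\le K$ has a smooth gauge transform with $|g\cdot A|_\infty\le C_K$. Indeed, for $p>d$, any sequence with curvature bounded in $L^p$ has a subsequence which is bounded in $W^{1,p}$ after $W^{2,p}$ gauge transformations \cite{Uhl82}, \cite[Thm.~A]{Weh04}, and these can be approximated by smooth ones.
\end{enumerate}

\subsection{Main result}

In Section~\ref{subsec:null} we construct a linear operator $\cG$ from $\g^d$-valued to $\g$-valued distributions. It is bounded from $\cC^{s-1}$ to $\cC^s$ for $s\in[0,2]$. For $\alpha\in(\frac12,\frac23)$ we set
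\begin{equation}\label{eq:Bdef}
\cB^\alpha=\{X\in\cC^{-\alpha}:\cG X\in\cC^{1-\alpha/2}\}\;,\qquad\|X\|_{\cB^\alpha}=|X|_{\cC^{-\alpha}}+|\cG X|_{\cC^{1-\alpha/2}}\;.
\end{equation}
Thus the gauge condition is $\cG X=0$, up to more regular terms.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\alpha\in(\frac12,\frac23)$.
\begin{enumerate}[label=(\roman*)]
\item\label{pt:space} $\cB^\alpha$ is a separable Banach space with $\cC^{-\alpha/2}\subset\cB^\alpha\subset\cC^{-\alpha}$. Smooth connections are dense in it, and smooth gauge transformations act continuously on it. For $\frac12<\alpha'<\alpha$, the inclusion $\cB^{\alpha'}\subset\cB^\alpha$ is compact.
\item\label{pt:flow} For every $K$ there is $T>0$ such that the solution map of \eqref{eq:DYM} extends from smooth data to an injective Lipschitz map $\cF$ from the ball of radius $K$ in $\cB^\alpha$ to $\cY^\alpha_T$. Each $\cF(X)$ is a smooth solution on $(0,T]$.
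\item\label{pt:fix} A flow line on $(0,T]$ is gauge equivalent to $\cF(X)$ for some $X\in\cB^\alpha$ if and only if $F\in\cW^{1+\alpha}_T$. If $|F|_{\cW^{1+\alpha}_T}\le K$, one can choose $X$ with $\|X\|_{\cB^\alpha}\le C(K,T)$. If moreover the flow line is smooth up to $t=0$, then $\inf_{g\in C^\infty}\|g\cdot A_0\|_{\cB^\alpha}\le C(K,T)$.
\item\label{pt:zero} For every $K$ there are $T>0$ and a Lipschitz map $X\mapsto(X_t)_{t\in[0,T]}$ from the ball of radius $K$ in $\cB^\alpha$ to $C([0,T],\cB^\alpha)$ such that $X_0=X$ and, for $t>0$, $X_t$ is a limit in $\cC^{-\alpha/2}$ of smooth gauge transforms of $\cF_t(X)$.
\end{enumerate}
\end{theorem}

We also write $\cF(X)$ for the continuation of this solution up to its maximal time. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. It contains Theorem~\ref{thm:informal}, and Corollary~\ref{cor:Uhl} follows at once from \ref{pt:space}--\ref{pt:fix}.

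\begin{remark}\label{rem:Wilson}
For $d=3$, \ref{F:unique} defines the regularised Wilson loops of $X\in\cB^\alpha$ at every time $t>0$. They are continuous in $X$. Indeed, near a given $X$, the map $\cF_s$ is continuous into $C^\infty$ for some $s>0$, by \ref{pt:flow} and \ref{F:smooth}. The interval $[s,t]$ is then covered by finitely many runs of \eqref{eq:DYM}, separated by fixed smooth gauge transformations.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
Choose $\alpha'\in(\frac12+\frac3p,\alpha)$ and put
\[
Z_n=\int_0^1t^{p(1+\alpha')/2-5/2}|F^n_t|^p_{L^p}\,\dd t\;.
\]
Then $\sup_n\E Z_n<\infty$. Let $t_*\in(0,1]$ be maximal such that $t|F^n_t|_\infty\le1$ on $(0,t_*]$. For $t\le t_*$ and $s\in[\frac t2,\frac{3t}4]$, \ref{F:Bochner} gives $|F^n_t|^2\lesssim\cP_{t-s}|F^n_s|^2$, and hence $|F^n_t|_\infty^p\lesssim t^{-3/2}|F^n_s|_{L^p}^p$. Averaging over $s$ yields
\[
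t^{(1+\alpha')/2}|F^n_t|_\infty\lesssim Z_n^{1/p}\qquad\text{for }t\le t_*\;.
\]
Since $\alpha'<1$, this also bounds $t_*$ from below in terms of $Z_n$. By Theorem~\ref{thm:main}\ref{pt:fix}, $\inf_g\|g\cdot A^n\|_{\cB^{\alpha'}}$ is bounded in probability. Let $g_n$ be the first element of a fixed countable dense subset of $C^\infty(\T^3,G)$ which attains this infimum up to $1$. Tightness follows from the compact inclusion in \ref{pt:space}.
\end{proof}

The rest of the article is organised as follows. In Section~\ref{sec:res} we compute the resonant part of the first Picard iterate and construct $\cG$ so that it cancels. In Section~\ref{sec:det} we solve \eqref{eq:DYM} on $\cB^\alpha$, and we give a linear criterion for a solution to be of the form $\cF(X)$. In Section~\ref{sec:gauge} we find a gauge in which a given flow line meets this criterion. Section~\ref{sec:proof} puts these steps together. Theorem~\ref{thm:dense} is proved in Appendix~\ref{app:dense}.

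\section{Resonant terms}\label{sec:res}

From now on $\alpha\in(\frac12,\frac23)$, $\cB=\cB^\alpha$ and $\beta=\alpha/2$. Then
\begin{equation}\label{eq:exponents}
2\alpha-1<\beta<1-\alpha\;.
\end{equation}
Write \eqref{eq:DYM} as $\partial_tA=\Delta A+\cM(A)$. Let $\cN(X,Y)_j=[X_i,2\partial_iY_j-\partial_jY_i]$, so that $\cN(X)=\cN(X,X)$ is the quadratic part of $\cM$. For $X\in\cC^1$, define
\[
\cR(X)=\int_0^1\cN(\cP_sX)\,\dd s\;.
\]
The mean of this expression is the quantity that diverges in \cite{Che24}.

\subsection{The resonance}

We extend the bracket complex-bilinearly to $\g\otimes\mathbb{C}$. For $p\in C_c^\infty(\R^d\times\R^d)$, put
\[
T_{p,n}(f,h)=\sum_{k,l\in\Z^d}p(2^{-n}k,2^{-n}l)\,[\hat f(k),\hat h(l)]\,e_{k+l}\;.
\]

\begin{lemma}\label{lem:null}
If $p$ vanishes on $\{k+l=0\}$, then $|T_{p,n}(f,h)|_{\cC^{-\beta}}\lesssim2^{-n\beta}|f|_\infty|h|_\infty$ for $n\ge-1$.
\end{lemma}

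\begin{proof}
The inverse Fourier transform of $p$ is integrable, so $|T_{p,n}(f,h)|_\infty\lesssim|f|_\infty|h|_\infty$. We can write $p=\ii(k+l)\cdot q$ with $q\in C_c^\infty$. Then $T_{p,n}=2^{-n}\dv T_{q,n}$, so that $|T_{p,n}(f,h)|_{\cC^{-1}}\lesssim2^{-n}|f|_\infty|h|_\infty$. Interpolate between the two bounds.
\end{proof}

We write $U\equiv U'$ if $|U-U'|_{\cC^{-\beta}}\lesssim|X|^2_{\cC^{-\alpha}}$. By \eqref{eq:exponents}, if $p$ is as in Lemma~\ref{lem:null}, then
\begin{equation}\label{eq:negligible}
|f_n|_\infty|h_n|_\infty\lesssim2^{n(2\alpha-1)}|X|_{\cC^{-\alpha}}^2\quad\Longrightarrow\quad\sum_nT_{p,n}(f_n,h_n)\equiv0\;.
\end{equation}

Decompose $X=X^\perp+\dd\omega_X$, where $\omega_X=\Delta^{-1}\dv X$ has mean zero and $\dv X^\perp=0$. Let $\Theta=(-\Delta)^{-1}$. For a $\g^d$-valued $Z$ and a $\g$-valued $\omega$, set
\begin{equation}\label{eq:aij}
Z^n=\varphi_nZ\;,\qquad\omega^n=\varphi_n\omega\;,\qquad a^n_{ij}=\delta_{ij}\,\omega^n+\tfrac12\Theta\partial_jZ^n_i\;.
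\end{equation}

\begin{lemma}\label{lem:resonance}
Let $X\in\cC^1$, $Z=X^\perp$ and $\omega=\omega_X$. Then
\[
\cR(X)_j\equiv\sum_{n\ge0}\Big([a^n_{ij},Z^n_i]+\tfrac12[\omega^n,\partial_j\omega^n]\Big)\;.
\]
\end{lemma}

\begin{proof}
The second argument of $\cN$ is differentiated, so $\int_1^\infty\cN(\cP_sX)\,\dd s\equiv0$. The integral over $(0,\infty)$ is a linear combination of bilinear multipliers with symbols $l_i/(|k|^2+|l|^2)$, applied to components of $X$. Decompose these with the partition of unity $\varphi(2^{-n}r)^2$, $n\ge-1$, where $r^2=(|k|^2+|l|^2)/2$. The $n$-th piece is $2^{-n}T_{p,n}$ with $p=\varphi(r)^2l_i/(|k|^2+|l|^2)$. On $\{k+l=0\}$ this symbol agrees with $\varphi(k)\varphi(l)l_i/(2|l|^2)$. Both symbols see only the frequencies of $X$ of size $\lesssim2^n$, and a smooth projection of $X$ onto these is $O(2^{n\alpha}|X|_{\cC^{-\alpha}})$. Hence \eqref{eq:negligible} gives
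\[
\cR(X)_j\equiv\tfrac12\sum_{n\ge0}\big[\varphi_nX_i,\ \Theta\varphi_n(2\partial_iX_j-\partial_jX_i)\big]\;.
\]
Substitute $X=Z+\dd\omega$. By \eqref{eq:negligible} again, we may move $\partial_i$ from one factor to the other with a change of sign. We omit the index $n$ and the sum over it. Since $\dv Z=0$, the four terms are
\begin{align*}
\tfrac12[Z_i,\Theta(2\partial_iZ_j-\partial_jZ_i)]&\equiv\tfrac12[\Theta\partial_jZ_i,Z_i]\;,&\tfrac12[Z_i,\Theta\partial_i\partial_j\omega]&\equiv0\;,\\
\tfrac12[\partial_i\omega,\Theta(2\partial_iZ_j-\partial_jZ_i)]&\equiv[\omega,Z_j]\;,&\tfrac12[\partial_i\omega,\Theta\partial_i\partial_j\omega]&\equiv\tfrac12[\omega,\partial_j\omega]\;.
\end{align*}
Their sum is the claimed expression.
\end{proof}

\subsection{The null gauge}\label{subsec:null}

We shall choose $\omega$ so that the second term of Lemma~\ref{lem:resonance} at level $n+\nu$ cancels the first term at level $n$, for a fixed integer $\nu$.

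Take $d^2$ regular simplices inscribed in the unit sphere of $\R^d$, such that their vertices and the negatives of these vertices are all distinct. Generic rotations of one simplex will do, since $d\ge2$. Dilate them by $2^\nu$ and round the vertices to integer points. For $\nu$ large we obtain sets $\Gamma_{ij}\subset\Z^d$, $1\le i,j\le d$, of $d+1$ points each, with three properties.
\begin{enumerate}[label=($\Gamma$\arabic*)]
\item\label{G:sep} The $2d^2(d+1)$ points $\pm\lambda$, $\lambda\in\Gamma_{ij}$, are at mutual distance at least $5$.
\item\label{G:plateau} The balls of radius $2$ around them lie in $\{\frac34\,2^\nu\le|k|\le\frac43\,2^\nu\}$.
\item\label{G:hull} The convex hull of each $\Gamma_{ij}$ contains the ball of radius $5$ around $0$.
\end{enumerate}
Let $\mathbf e_j$ be the $j$-th unit vector. By \ref{G:hull}, the barycentric coordinates of $2\mathbf e_j-l$ with respect to $\Gamma_{ij}$ are positive affine functions of $l$ for $|l|\le2$. Extend their square roots to real functions $\sigma_\lambda\in C_c^\infty(\R^d)$, $\lambda\in\Gamma_{ij}$. Then
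\begin{equation}\label{eq:bary}
\sum_{\lambda\in\Gamma_{ij}}\sigma_\lambda(l)^2(\lambda+l)=2\mathbf e_j\qquad\text{for }|l|\le2\;.
\end{equation}
For a parameter $\mu>0$, and with the notation \eqref{eq:aij}, define $S(Z,\omega)=\sum_{n\ge0}S^n$ by
\begin{equation}\label{eq:S}
S^n=\sum_{i,j}\sum_{\lambda\in\Gamma_{ij}}\re\big(e_{2^n\lambda}\,\sigma_\lambda(2^{-n}D)f^n_{ij}\big)\;,\qquad f^n_{ij}=\mu\,a^n_{ij}+\ii\,\mu^{-1}2^{-n}Z^n_i\;.
\end{equation}
By \ref{G:plateau},
\begin{equation}\label{eq:blocks}
\varphi_{n+\nu}S=S^n\quad(n\ge0)\;,\qquad\varphi_nS=0\quad(n<\nu)\;.
\end{equation}
The map $S$ is linear, of the form $S(Z,\omega)=S_1Z+\mu S_2\omega$ with $S_2$ independent of $\mu$. By \eqref{eq:blocks}, the operators $S_1\colon\cC^{s-1}\to\cC^s$ and $S_2\colon\cC^s\to\cC^s$ are bounded, uniformly in $s\in[0,2]$. We fix $\mu$ so small that $\mu S_2$ has norm at most $\frac12$ for all such $s$, and define
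\[
L=(1-\mu S_2)^{-1}S_1\;,\qquad\cG X=\omega_X-LX^\perp\;.
\]
These operators do not depend on $\alpha$. They are bounded from $\cC^{s-1}$ to $\cC^s$ for $s\in[0,2]$, and they take values in functions of mean zero. By construction,
\begin{equation}\label{eq:Gprops}
LZ=S(Z,LZ)\;,\qquad X=X^\perp+\dd LX^\perp+\dd\cG X\;,\qquad\cG\dd\omega=\omega\ \text{ if }\hat\omega(0)=0\;.
\end{equation}

\begin{lemma}\label{lem:space}
Theorem~\ref{thm:main}\ref{pt:space} holds.
\end{lemma}

\begin{proof}
The inclusions follow from the mapping properties of $\cG$. By \eqref{eq:Gprops}, the map $X\mapsto(X^\perp,\cG X)$ identifies $\cB$ with the product of the divergence-free fields in $\cC^{-\alpha}$ and the functions of mean zero in $\cC^{1-\beta}$. This gives completeness, separability and the compact inclusion. Smooth pairs are dense in this product, and they correspond to elements of $\cC^1$. These are limits of smooth connections in $\cC^{-\beta}$, and hence in $\cB$.

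It remains to show that multiplication by a smooth $\mathrm{End}(\g)$-valued function $h$ is bounded on $\cB$. In \eqref{eq:Bdef} we may replace $\cG X$ by $\cG'X=(1-\mu S_2)\cG X=\omega_X-S(X^\perp,\omega_X)$. The operator $\cG'$ is a finite sum of scalar operators $\sum_n2^{-n}e_{2^n\lambda}\sigma(2^{-n}D)$, with $\lambda\in\Z^d$ and $\sigma\in C_c^\infty$, applied to the components of $X$. For $q\in\Z^d$, we have
\[
\big|\big(\sigma(2^{-n}(D+q))-\sigma(2^{-n}D)\big)X\big|_\infty\lesssim(1+|q|)^22^{n(\alpha-1)}|X|_{\cC^{-\alpha}}\;,
\]
and the frequencies involved are $\lesssim2^n+|q|$. Summing over $n$, the commutator of $\cG'$ with multiplication by $e_q$ maps $\cC^{-\alpha}$ to $C^1$ with norm $\lesssim(1+|q|)^3$. Now expand $h$ in its Fourier series.
\end{proof}

\begin{proposition}\label{prop:null}
For all smooth $X$, $|\cR(X)|_{\cC^{-\beta}}\lesssim\|X\|_\cB^2$. Hence, by polarisation, $\cR$ extends to a continuous quadratic map $\cB\to\cC^{-\beta}$.
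\end{proposition}

\begin{proof}
For $Y\in\cC^{-\alpha}$ and $r\in\cC^{-\beta}$, we have
\begin{equation}\label{eq:cross}
|\cN(\cP_sY,\cP_sr)|_\infty+|\cN(\cP_sr,\cP_sY)|_\infty\lesssim s^{-(1+\alpha+\beta)/2}|Y|_{\cC^{-\alpha}}|r|_{\cC^{-\beta}}\;,
\end{equation}
which is integrable by \eqref{eq:exponents}. This controls all terms that contain the summand $r=\dd\cG X$ of \eqref{eq:Gprops}. It therefore suffices to prove $\cR(X)\equiv0$ when $X=Z+\dd\omega$, with $Z$ smooth and divergence-free and $\omega=LZ\in\cC^2$. For such $X$, all series below converge absolutely.

Since $\omega=S(Z,\omega)$, \eqref{eq:blocks} gives
\[
\sum_{n\ge0}[\omega^n,\partial_m\omega^n]=\sum_{n\ge0}[S^n,\partial_mS^n]\;,\qquad1\le m\le d\;.
\]
Put $w_\lambda=\sigma_\lambda(2^{-n}D)f^n_{ij}$ for $\lambda\in\Gamma_{ij}$. Both $w_\lambda$ and $f^n_{ij}$ are $O(2^{n(\alpha-1)}|X|_{\cC^{-\alpha}})$ and have frequencies in $\{|k|\le\frac32\,2^n\}$. Expand $S^n=\frac12\sum_\lambda(e_{2^n\lambda}w_\lambda+e_{-2^n\lambda}\bar w_\lambda)$ in both arguments of the bracket. By \ref{G:sep}, a product of two terms whose carrier frequencies are not opposite has all its frequencies of size at least $2^n$. Its norm in $\cC^{-\beta}$ is then $O(2^{n(2\alpha-1-\beta)}|X|_{\cC^{-\alpha}}^2)$, which is summable. Thus
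\[
\sum_n[S^n,\partial_mS^n]\equiv\frac12\re\sum_n\sum_{i,j}\sum_{\lambda\in\Gamma_{ij}}[\bar w_\lambda,(\ii2^n\lambda_m+\partial_m)w_\lambda]\;.
\]
For fixed $n,i,j$, the sum over $\lambda$ is a bilinear multiplier applied to $(\bar f^n_{ij},f^n_{ij})$. In the rescaled variables, its symbol is
\[
\ii2^n\sum_{\lambda\in\Gamma_{ij}}\sigma_\lambda(-k)\sigma_\lambda(l)(\lambda_m+l_m)\;.
\]
By \eqref{eq:bary}, this equals $\ii2^{n+1}\delta_{jm}$ when $k+l=0$ and $|l|\le2$. We insert in both variables a cutoff which equals $1$ on the ball of radius $\frac32$ and is supported in the ball of radius $2$, and apply \eqref{eq:negligible}. Since $[\bar f,f]=2\ii[\re f,\im f]$, we obtain
\[
\tfrac12\sum_n[S^n,\partial_mS^n]\equiv-\sum_n\sum_i2^n[\re f^n_{im},\im f^n_{im}]=-\sum_n[a^n_{im},Z^n_i]\;.
\]
Lemma~\ref{lem:resonance} now gives $\cR(X)\equiv0$.
\end{proof}

\section{Deterministic bounds}\label{sec:det}

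We first separate from the Duhamel integral a part which always converges.

\begin{lemma}\label{lem:K}
The formula
\[
\cK_Tf_t=\int_0^t(\cP_{t-s}-\cP_t)f_s\,\dd s-\cP_t\int_t^Tf_s\,\dd s
\]
defines a bounded operator $\cK_T\colon\cW^{2+\beta}_T\to\cY^\beta_T$, and $(\partial_t-\Delta)\cK_Tf=f$.
\end{lemma}

\begin{proof}
For $s\le t/2$, write $\cP_{t-s}-\cP_t=-\int_{t-s}^t\Delta\cP_r\,\dd r$. Then, for $k=0,1$,
\[
t^{k/2}|\nabla^k\cK_Tf_t|_\infty\lesssim\int_0^{t/2}\frac st|f_s|_\infty\,\dd s+\int_{t/2}^t\Big(\frac t{t-s}\Big)^{k/2}|f_s|_\infty\,\dd s+\int_t^T|f_s|_\infty\,\dd s\;.
\]
The right-hand side is $O(t^{-\beta/2}|f|_{\cW^{2+\beta}_T})$ because $0<\beta<2$. It is $o(t^{-\beta/2})$ by dominated convergence. The last claim follows by differentiation.
\end{proof}

For $X\in\cB$, \eqref{eq:exponents} gives $\cN(\cP X)\in\cW_1^{2+\beta}$. By Lemma~\ref{lem:K} and Proposition~\ref{prop:null},
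\[
\cQ(X)=\cK_1\cN(\cP X)+\cP\cR(X)
\]
is a continuous quadratic map $\cB\to\cY^\beta_1$. For smooth $X$ it equals $\cD\cN(\cP X)$. For $X\in\cB$ and $A=\cP X+v$ with $v\in\cY^\beta_T$, define
\[
\cJ(X,A)=\cQ(X)+\cD\big[\cM(A)-\cN(\cP X)\big]\;.
\]
Each term in the square bracket is either cubic, or quadratic with a factor $v$. It is therefore $O(s^{\delta-1})$ with $\delta=\frac12-\frac{3\alpha}4>0$. By \eqref{eq:Duhamel}, the last term is a polynomial map of $(X,v)$ with values in $\cY^\beta_T$, whose multilinear coefficients have norm $O(T^\delta)$. We have $(\partial_t-\Delta)\cJ(X,A)=\cM(A)$, and
\begin{equation}\label{eq:Jinv}
\cJ(X+r,A)=\cJ(X,A)\qquad\text{for all }r\in\cC^{-\beta}\;.
\end{equation}
Indeed, $\cQ(X+r)-\cQ(X)=\cD[\cN(\cP X+\cP r)-\cN(\cP X)]$ for smooth $X$ and $r$, and both sides are continuous on $\cB\times\cC^{-\beta}$ by \eqref{eq:cross}.

\begin{proposition}\label{prop:flow}
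Theorem~\ref{thm:main}\ref{pt:flow} holds. Moreover, $X\mapsto\cF(X)-\cP X$ is Lipschitz from the same ball to $\cY^\beta_T$, and $\cF(X)$ is the only $A\in\cP X+\cY^\beta_T$ such that
\begin{equation}\label{eq:FP}
A=\cP X+\cJ(X,A)\;.
\end{equation}
\end{proposition}

\begin{proof}
Let $\|X\|_\cB\le K$ with $K\ge1$. For $T$ small in terms of $K$, the map $v\mapsto\cJ(X,\cP X+v)$ is a contraction on a ball of radius $CK^2$ in $\cY^\beta_T$, and it is Lipschitz in $X$. Its fixed point defines $\cF(X)=\cP X+v$. This solves \eqref{eq:DYM}, and is smooth for $t>0$ by parabolic regularity. Any other solution of \eqref{eq:FP} agrees with it for small times, by the contraction on a larger ball, and then for all times. For smooth $X$, \eqref{eq:FP} is the usual mild formulation.

If $\cF(X)=\cF(X')$, then $\cP(X-X')\in\cY^\beta_T$, so $X-X'\in\cC^{-\beta}$. By \eqref{eq:Jinv} and \eqref{eq:FP}, $\cP X=\cP X'$. Hence $\cF$ is injective.
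\end{proof}

Next we show how to recognise the solutions $\cF(X)$. For $T=4^{-n_0}$ with $n_0\ge0$, put
\[
\Pi_>=\sum_{n\ge n_0}\varphi_n^2\;,\qquad\Psi u=\sum_{n\ge n_0}\varphi_n^2\,e^{-4^{-n}\Delta}\,u_{4^{-n}}\;.
\]
The symbol $\varphi(k)^2e^{|k|^2}$ is smooth and supported in an annulus. Hence $\Psi\colon\cW^a_T\to\cC^{-a}$ is bounded uniformly in $T$, for $a\in\{\alpha,\beta\}$. Moreover $\Psi\cP=\Pi_>$, and $1-\Pi_>$ involves finitely many Fourier modes. Therefore
\begin{equation}\label{eq:Psi}
\Psi(\cP Y+v)-Y=\Psi v-(1-\Pi_>)Y\in\cC^{-\beta}\qquad\text{for }Y\in\cC^{-\alpha},\ v\in\cW^\beta_T\;.
\end{equation}

\begin{lemma}\label{lem:recognise}
Let $A\in\cW^\alpha_T$ solve \eqref{eq:DYM}. Then $A=\cF(X)$ for some $X\in\cB$ if and only if $\cG\Psi A\in\cC^{1-\beta}$. For fixed $T$, the element $X$ is a Lipschitz function of $(A,\cG\Psi A)\in\cW^\alpha_T\times\cC^{1-\beta}$ on bounded sets.
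\end{lemma}

\begin{proof}
Necessity follows from Proposition~\ref{prop:flow} and \eqref{eq:Psi}. Conversely, $A\in\cY^\alpha_T$ by \ref{F:smooth}, so $\cM(A)\in\cW^{2+\beta}_T$ and $v=\cK_T\cM(A)\in\cY^\beta_T$. The function $A-v$ solves the heat equation, so it equals $\cP Y$ for some $Y\in\cC^{-\alpha}$. By \eqref{eq:Psi} and the hypothesis, $Y\in\cB$.

Now $v-\cJ(Y,A)\in\cY^\beta_T$ also solves the heat equation, so it equals $\cP r$ for some $r\in\cC^{-\beta}$. Put $X=Y+r$. By \eqref{eq:Jinv},
\[
A=\cP X+\cJ(Y,A)=\cP X+\cJ(X,A)\;,
\]
and so $A=\cF(X)$. Each of these steps is Lipschitz on bounded sets.
\end{proof}

As in the Coulomb gauge, regularity of the curvature implies regularity of the connection.

\begin{lemma}\label{lem:regular}
Let $X\in\cB$ and suppose that the curvature of $\cF(X)$ stays bounded as $t\to0$. Then $X\in\cC^{-\beta}$, and $\cF_t(X)\to X$ in $\cC^{-\beta}$ as $t\to0$.
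\end{lemma}

\begin{proof}
Write $A=\cF(X)=\cP X+v$. Since $2\alpha<1+\beta$,
\[
\cP(\partial_iX_j-\partial_jX_i)=F_{ij}-[A_i,A_j]-\partial_iv_j+\partial_jv_i\in\cW^{1+\beta}_T\;.
\]
As $\Delta X_j^\perp=\partial_i(\partial_iX_j-\partial_jX_i)$, we get $X^\perp\in\cC^{-\beta}$, and then $X\in\cC^{-\beta}$ by \eqref{eq:Gprops}. Hence $A\in\cY^\beta_T$. By \eqref{eq:Jinv}, $A-\cP X=\cJ(0,A)=\cD\cM(A)$, which tends to $0$ uniformly as $t\to0$ by \eqref{eq:Duhamel}.
\end{proof}

\section{Gauge fixing}\label{sec:gauge}

Let $(V,A)$ be a flow line and put $W=V-\dv A$. Given a smooth $g$, write $h_i=g^{-1}\partial_ig$. Then $g\cdot A=g(A-h)g^{-1}$ and $\dv(g\cdot A)=g(\dv A-\partial_ih_i-[A_i,h_i])g^{-1}$. So the transformed flow line is in the DeTurck gauge exactly when
\[
g^{-1}\partial_tg=\partial_ih_i+[A_i,h_i]+W\;.
\]
We take $g=e^{-w}$ with $w$ small and $\g$-valued. Let $J(w)=\int_0^1e^{s\ad w}\,\dd s$, so that $h=-J(w)\dd w$. The equation becomes
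\begin{equation}\label{eq:w}
\partial_tw=\Delta w+H(w)\;,\qquad H(w)=J(w)^{-1}\big((\partial_iJ(w))\partial_iw+[A_i,J(w)\partial_iw]-W\big)\;.
\end{equation}
The transformed connection is
\begin{equation}\label{eq:E}
e^{-w}\cdot A=A+\dd w+E(w)\;,\qquad E(w)=(e^{-\ad w}-1)A+(e^{-\ad w}J(w)-1)\dd w\;.
\end{equation}
The initial value of $w$ is free, and we use it to impose the null gauge.

\begin{proposition}\label{prop:fix}
For each $K\ge1$ there is $T_K>0$ such that the following holds for $T=4^{-n_0}\le T_K$. Let $(V,A)$ be a flow line on $(0,T]$ with $A\in\cW^\alpha_T$, let $\chi\in\cC^{1-\beta}(\T^d,\g)$, and suppose that
\begin{equation}\label{eq:hyp}
|A|_{\cW^\alpha_T}\le K\;,\qquad|W_t|_\infty\le Kt^{-\alpha}\;,\qquad|\chi|_{\cC^{1-\alpha}}\le K\;.
\end{equation}
Then $(V,A)$ is gauge equivalent to $\cF(X)$ for an element $X=X(A,\chi)\in\cB$, which also depends on $V$ and $T$. Its norm is bounded in terms of $K$, $T$ and $|\chi|_{\cC^{1-\beta}}$. Moreover:
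\begin{enumerate}[label=(\alph*)]
\item\label{fix:lip} when $W=0$, $X$ is a Lipschitz function of $(A,\chi)\in\cW^\alpha_T\times\cC^{1-\beta}$ on bounded sets;
\item\label{fix:id} if $W=0$, $A=\cF(X')$ and $\chi=\cG\Psi A$, then $X=X'$;
\item\label{fix:smooth} if $(V,A)$ is smooth up to $t=0$, then $X$ is a limit in $\cC^{-\beta}$ of smooth gauge transforms of $A_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\kappa=(1-\alpha)/2$ and $\varepsilon=KT^\kappa$. Consider the Banach space of bounded continuous $\g$-valued $w$ on $(0,T]\times\T^d$ with $\nabla w\in\cW^\alpha_T$, normed by
\[
|w|_*=T^{-\kappa}\sup_{t\le T}|w_t|_\infty+|\nabla w|_{\cW^\alpha_T}\;.
\]
There is $C_0\ge1$, independent of $T$, such that
\begin{equation}\label{eq:C0}
\begin{gathered}
|\cP\Pi_>\zeta|_*\le C_0|\zeta|_{\cC^{1-\alpha}}\;,\qquad|\cG\Psi u|_{\cC^{1-\alpha}}\le C_0|u|_{\cW^\alpha_T}\;,\\
|\cD f|_*\le C_0T^\kappa\sup_{t\le T}t^\alpha|f_t|_\infty\;.
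\end{gathered}
\end{equation}
The first bound uses $\sum_{n\ge n_0}2^{-n(1-\alpha)}\lesssim T^\kappa$. The last is \eqref{eq:Duhamel} with $\delta=2\kappa$. We solve
\begin{equation}\label{eq:wFP}
w=\cP\Pi_>\zeta(w)+\cD H(w)\;,\qquad\zeta(w)=\chi-\cG\Psi\big(A+E(w)+\dd\cD H(w)\big)\;,
\end{equation}
in the ball $|w|_*\le4C_0^2K$. On this ball $|w|_\infty\lesssim\varepsilon$, so $J(w)$ is invertible if $\varepsilon$ is small. For $w,w'$ in the ball, \eqref{eq:w}, \eqref{eq:E} and \eqref{eq:hyp} give
\begin{align*}
t^\alpha|H(w)_t|_\infty&\lesssim K^2\;,&t^\alpha|H(w)_t-H(w')_t|_\infty&\lesssim K|w-w'|_*\;,\\
|E(w)|_{\cW^\alpha_T}&\lesssim\varepsilon K\;,&|E(w)-E(w')|_{\cW^\alpha_T}&\lesssim\varepsilon|w-w'|_*\;.
\end{align*}
By \eqref{eq:C0}, the right-hand side of \eqref{eq:wFP} has norm at most $2C_0^2K+O(\varepsilon K)$ and Lipschitz constant $O(\varepsilon)$. For small $\varepsilon$ it is therefore a contraction of the ball. This determines $T_K$.

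The fixed point $w$ solves \eqref{eq:w}, so it is smooth for $t>0$, and $B=e^{-w}\cdot A\in\cW^\alpha_T$ solves \eqref{eq:DYM}. Write $\zeta=\zeta(w)$. By \eqref{eq:E} and \eqref{eq:wFP},
\[
B=\cP\dd\Pi_>\zeta+\big(A+E(w)+\dd\cD H(w)\big)\;.
\]
Using $\Psi\cP=\Pi_>$ and the last identity in \eqref{eq:Gprops}, we find
\[
\cG\Psi B=\Pi_>^2\zeta+(\chi-\zeta)=\chi-(1-\Pi_>^2)\zeta\;.
\]
The last term involves finitely many Fourier modes, so $\cG\Psi B\in\cC^{1-\beta}$. By Lemma~\ref{lem:recognise}, $B=\cF(X)$ for some $X\in\cB$ with the stated bound.

When $W=0$, the map in \eqref{eq:wFP} is Lipschitz in $(A,\chi)$. Hence so are $w$, $B$ and $\cG\Psi B$, and Lemma~\ref{lem:recognise} gives \ref{fix:lip}. In case \ref{fix:id}, the fixed point is $w=0$. In case \ref{fix:smooth}, the curvature of $B$ is bounded, so $B_t\to X$ in $\cC^{-\beta}$ by Lemma~\ref{lem:regular}. With $g_t=e^{-w_t}$, we have
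\[
g_t\cdot A_0=B_t+g_t(A_0-A_t)g_t^{-1}\;,
\]
and the last term tends to $0$ uniformly.
\end{proof}

It remains to obtain \eqref{eq:hyp} from a bound on the curvature alone.

\begin{lemma}\label{lem:temporal}
Let a flow line on $(0,T]$ satisfy $F\in\cW^{1+\alpha}_T$ and $|F|_{\cW^{1+\alpha}_T}\le K$. There are $t_1,K_1>0$, depending only on $K$ and $T$, and a gauge on $(0,t_1]$ in which
\[
V=0\;,\qquad A\in\cW^\alpha_{t_1}\;,\qquad|A|_{\cW^\alpha_{t_1}}\le K_1\;,\qquad|\dv A_t|_\infty\le K_1t^{-\alpha}\;.
\]
If the flow line is smooth up to $t=0$, then so is the gauge transformation.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $K$ and $T$. Decreasing $T$, we may assume that $t|F_t|_\infty\le1$. For a large constant $c$, \ref{F:Bochner} shows that $u_s=(s-\frac t2)|\bD F_s|^2+c|F_s|^2$ satisfies $(\partial_s-\Delta)u\lesssim u/t$ on $[\frac t2,t]$. The maximum principle gives $t^{1/2}|\bD F_t|_\infty\lesssim|F_{t/2}|_\infty$. Hence $\bD F\in\cW^{2+\alpha}_T$, with norm $\lesssim1$.

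By \ref{F:Uhl}, $A_{T/2}$ has a gauge transform of supremum norm $\lesssim1$. We run \eqref{eq:DYM} from it for a short fixed time. By Proposition~\ref{prop:flow} and \ref{F:unique}, there is $t_1\in(\frac T2,T]$, depending only on $K$ and $T$, and a smooth $g_1$ such that $|g_1\cdot A_{t_1}|_{C^1}\lesssim1$.

Solve $\partial_tg=gV$ backwards in time from $g_{t_1}=g_1$, and apply $g$. In the new gauge $V=0$. Since $\bD_j\bD_iF_{ij}=0$, we have
\[
\partial_tA_j=\bD_iF_{ij}\;,\qquad\partial_t\dv A=-[A_j,\bD_iF_{ij}]\;.
\]
Integrating the first identity over $[t,t_1]$ shows that $A\in\cW^\alpha_{t_1}$, with norm $\lesssim1$. The second then gives $|\dv A_t|_\infty\lesssim1+\int_t^{t_1}s^{-1-\alpha}\,\dd s\lesssim t^{-\alpha}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Parts \ref{pt:space} and \ref{pt:flow} are Lemma~\ref{lem:space} and Proposition~\ref{prop:flow}.

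In \ref{pt:fix}, the condition on $F$ is necessary because $\cF(X)$ lies in $\cY^\alpha_{T'}$ for small $T'$ and $|F|$ is gauge invariant. For the converse, apply Lemma~\ref{lem:temporal} and then Proposition~\ref{prop:fix} with $\chi=0$, on a time interval that depends only on $K$ and $T$. The last claim follows from Proposition~\ref{prop:fix}\ref{fix:smooth} and the inclusion $\cC^{-\beta}\subset\cB$.

For \ref{pt:zero}, choose $T_1$ and $K_1\ge1$ such that $A=\cF(X)$ satisfies $|A|_{\cW^\alpha_{T_1}}\le K_1$ whenever $\|X\|_\cB\le K$. Fix $T=4^{-n_0}\le\min(T_1/2,T_{C_0K_1})$. For $t\in[0,T]$, let $A^t=A_{t+\cdot}$ be the shifted solution. The map $A\mapsto A^t$ has norm at most $1$ from $\cW^\alpha_{T_1}$ to $\cW^\alpha_T$. The map $t\mapsto A^t$ is continuous, because $s^{\alpha/2}|A_s|_\infty\to0$ as $s\to0$.

Put $\chi=\cG\Psi A$. Then $|\chi|_{\cC^{1-\alpha}}\le C_0K_1$ by \eqref{eq:C0}. By Proposition~\ref{prop:flow} and \eqref{eq:Psi}, $\chi\in\cC^{1-\beta}$ is a Lipschitz function of $X$. Define $X_t=X(A^t,\chi)$ by Proposition~\ref{prop:fix}. Part \ref{fix:lip} gives continuity in $t$ and the Lipschitz dependence on $X$. Part \ref{fix:id} gives $X_0=X$. For $t>0$, part \ref{fix:smooth} applies to $A^t$, whose initial value is $\cF_t(X)$. \qed

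\begin{proof}[Proof of Corollary~\ref{cor:GFF}]
Let $A^\varepsilon$ solve \eqref{eq:DYM} with initial value $\Phi^\varepsilon$. By \cite[Thm.~1.2]{CM24} (see also \cite{CC23,CCHS24}), there are a random time $T>0$ and a solution $A$ such that $A^\varepsilon\to A$ in $\cW^\alpha_T$ almost surely. Let $K=\lceil|A|_{\cW^\alpha_T}\rceil+1$, and replace $T$ by the largest $4^{-n_0}\le\min(T,T_K)$. Set $X=X(A,0)$. This is measurable, by Proposition~\ref{prop:fix}\ref{fix:lip}. By the same statement, $X(A^\varepsilon,0)\to X$ in $\cB$. By \ref{fix:smooth}, each $X(A^\varepsilon,0)$ is a limit in $\cB$ of smooth gauge transforms of $\Phi^\varepsilon$.

Finally, by \cite[Prop.~2.9]{CCHS24}, the flow of an element of the state space of that article satisfies $|A_t|_\infty\lesssim t^{\eta/2}$ for small $t$. It therefore lies in $\cW^\alpha_T$ for some $T>0$, and Proposition~\ref{prop:fix} applies.
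\end{proof}

\appendix

\section{Density of gauge orbits}\label{app:dense}

In this appendix we prove Theorem~\ref{thm:dense}. Let $\xi,\xi'$ be independent standard Gaussian vectors in $\R^n$, for any $n$. We use two inequalities. First, for a linear map $h\colon\R^n\to C^\infty(\T^3,\g^3)$,
\begin{equation}\label{eq:ideal}
\E\|h(\xi)\|\lesssim\sup_{|a|\le1}|h(a)|_{H^1}\;,
\end{equation}
uniformly in $n$. To see this, let the right-hand side equal $1$. The covariance of $(\Pi_N-\Pi_0)h(\xi)$ is then dominated by that of $\Pi_N\Phi$. Adding an independent centred Gaussian and using Jensen's inequality gives $\E\|(\Pi_N-\Pi_0)h(\xi)\|\le\E\|\Pi_N\Phi\|$. Now let $N\to\infty$. The zero mode lies in a fixed finite-dimensional space and contributes $O(1)$. In particular, the case $n=1$ gives $\|\cdot\|\lesssim|\cdot|_{H^1}$.

Second, the Maurey--Pisier inequality \cite[Thm.~2.2]{Pis86} states that
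\begin{equation}\label{eq:MP}
\E\|Q(\xi)-\E Q(\xi)\|\le\tfrac\pi2\,\E\|Q'(\xi)\xi'\|
\end{equation}
for every $C^1$ map $Q$ from $\R^n$ to a Banach space whose derivative has polynomial growth.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Since $\g=[\g,\g]$, we can write $B-A=\sum_{r=1}^Rf_r[S_r,T_r]\,\dd x^{j_r}$ with $S_r,T_r\in\g$ and $f_r$ smooth and real. For $M\ge2$ and large $N$, define $\varepsilon>0$ by
\[
\varepsilon^{-2}=\sum_{N\le|k|\le MN}|k_1||k|^{-4}\asymp\log M\;.
\]
Let $u_1,\dots,u_R$ be independent real stationary Gaussian fields, with variance $\varepsilon^2|k|^{-4}$ in the modes $N\le|k|\le MN$ and no other modes. Define $v_r$ by $\hat v_r(k)=\ii\operatorname{sgn}(k_{j_r})\hat u_r(k)$. Then $\E[u_rv_r]=0$ and $\E[v_r\partial_iu_r]=-\E[u_r\partial_iv_r]=\delta_{ij_r}$. Consequently,
\[
w=\sum_r(f_ru_rS_r+v_rT_r)\qquad\text{satisfies}\qquad-\tfrac12\,\E\,[w,\dd w]=B-A\;.
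\]
With $J$ as in Section~\ref{sec:gauge},
\[
e^w\cdot A=A-\dd w+Q\;,\qquad Q=(e^{\ad w}-1)A-(J(w)-1)\dd w\;.
\]
All derivatives of $e^{\ad w}$ and $J(w)$ with respect to $w$ are bounded, since $\ad w$ is skew-symmetric. We regard $w=w(\xi)$ as a linear function of a standard Gaussian vector. For $k=0,1,2$ and $|a|\le1$, we have
\begin{equation}\label{eq:wbounds}
|w(a)|_{H^k}\le C\varepsilon N^{k-2}\;,\qquad\big(\E|\nabla^kw|_\infty^2\big)^{1/2}\le C_MN^{k-2/5}\;,
\end{equation}
where $C$ does not depend on $M$ or $N$. The second bound holds because $\nabla^kw(x)$ has size $N^{k-1/2}$, and the supremum of a Gaussian trigonometric polynomial exceeds its pointwise size by at most a logarithm of its degree. We estimate three terms.

\emph{The linear term.} By \eqref{eq:ideal} and \eqref{eq:wbounds}, $\E\|\dd w\|\le C\varepsilon$.

\emph{The fluctuation of $Q$.} The derivative of $Q$ in a direction $w'$ has $H^1$ norm at most a constant times
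\[
|w'|_{L^2}\big(1+|\nabla w|_\infty^2+|\nabla^2w|_\infty\big)+|w'|_{H^1}\big(1+|\nabla w|_\infty\big)+|w'|_{H^2}|w|_\infty\;.
\]
We apply \eqref{eq:MP}, then \eqref{eq:ideal} conditionally on $\xi$, and then \eqref{eq:wbounds}. This gives $\E\|Q-\E Q\|\le C_MN^{-2/5}$.

\emph{The mean of $Q$.} Let $U=(u_r,v_r)_{r\le R}$. We have $Q+\frac12[w,\dd w]=q(x,U(x),\nabla U(x))$ for a smooth function $q$, independent of $M$ and $N$, such that
\[
|q(x,y,z)|+|\partial_xq(x,y,z)|\lesssim(1+|y|)^C\big(|y|+|y|^2|z|\big)\;.
\]
By stationarity, $\E Q-(B-A)=\E q(\cdot,U(0),\nabla U(0))$. In every $L^p$ of the probability space, $U(0)=O(N^{-1/2})$ and $\nabla U(0)=O(N^{1/2})$, with constants depending on $M$. Hence
\[
\|\E Q-(B-A)\|\lesssim|\E Q-(B-A)|_{C^1}\le C_MN^{-1/2}\;.
\]

Altogether, $\E\|e^w\cdot A-B\|\le C(\log M)^{-1/2}+C_MN^{-2/5}$. Letting $N\to\infty$ and then $M\to\infty$ proves the first claim. If a gauge-invariant function is continuous at $B$, it follows that it takes the same value at $A$ as at $B$, for every $A$.
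\end{proof}

\end{document}
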